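# Link Up or Count Fast: A Dichotomy for Counting Homomorphisms of Unbounded Arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that counting homomorphisms from a recursively enumerable class of relational structures, of arbitrary arity, is fixed-parameter tractable if the class has bounded submodular width, and is #W[1]-hard otherwise. The tractability statement was open. We extend the linkage capacity of Curticapean, Döring, Neuen and Wang to hypergraphs and show that large linkage capacity is the only obstruction to fast counting. The proof also improves Marx's bound $\mathrm{subw}=O(\mathrm{adw}^4)$ to $O(\mathrm{adw}\sqrt{\log \mathrm{adw}})$, which is best possible.

## 1. Introduction

An *instance* on a hypergraph $H=(V,E)$ lists a relation $R_e$ on the variables of each edge $e$. A *solution* is an assignment to $V$ whose restriction to every $e$ lies in $R_e$. Let $N$ be the size of the instance. For which classes of hypergraphs can the solutions be counted in time $f(H)N^{O(1)}$?

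### Previous results

For bounded arity, Dalmau and Jonsson [3] showed that the answer is bounded treewidth. For unbounded arity, the relevant measures are adaptive, submodular, sharp-submodular and fractional hypertree width:
$$\mathrm{adw}\le \mathrm{subw}\le \#\mathrm{subw}\le \mathrm{fhw}.$$

- Marx [2] proved that *deciding* whether a solution exists is fixed-parameter tractable (FPT) for bounded subw. His converse assumed the Exponential Time Hypothesis (ETH), which has since been refuted (see [16]). Lanzinger [6] restored the converse by proving W[1]-hardness for unbounded subw.
- *Counting* is FPT for bounded fhw [4], and more generally for bounded #subw [5]. No bound on #subw in terms of subw was known, and fhw can be unbounded when subw is bounded [2].
- Lanzinger [6] closed this gap for classes of bounded incidence degeneracy or bounded independence number. The general case is stated as open in [6] and [7].
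- The best general upper bound on subw in terms of adw was $O(\mathrm{adw}^4)$ [2, Corollary 6.10]. The two widths were separated on a 32-vertex graph in [10].

### New results

Throughout, $a=\mathrm{adw}(H)$ and $w=\mathrm{subw}(H)$. Logarithms are binary, implied constants are absolute, and $f$ denotes computable functions. Nothing below assumes ETH.

**Theorem 1 (counting).**

1. The solutions of an instance on $H$ can be counted deterministically in time $f(H)N^{O(a\sqrt{\log 2a})}$. The same number of operations suffices for weighted sums over any commutative semiring.
2. Let $\mathcal A$ be a recursively enumerable class of relational structures. Counting homomorphisms from $A\in\mathcal A$ to an input structure, parameterized by $A$, is FPT if the hypergraphs of $\mathcal A$ have bounded submodular width. Otherwise it is #W[1]-hard under parameterized Turing reductions.

The structural result behind this uses the linkage capacity $\gamma=\gamma(H)$, defined in Section 2.

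**Theorem 2 (widths).** Every hypergraph satisfies
$$\gamma/3\le a\le w\le\#\mathrm{subw}(H)=O\bigl(\min\{\gamma\log 2\gamma,\ a\sqrt{\log 2a}\}\bigr).$$
There are families of unbounded width with $w=\Omega(a\sqrt{\log 2a})$, and others with $a=\Omega(\gamma\log 2\gamma)$.

We obtain three further results.

**Theorem 3 (simulation).** Consider a system of at most $\lceil\gamma/40\rceil=\Omega(w/\log 2w)$ constraints, each given by a truth table on at most $L$ Boolean variables, with every variable in some constraint. In time $f(H)2^{O(L)}$ it can be transformed into an instance on $H$ with the same number of solutions.

Thus a 3-CNF formula with $m$ clauses becomes an instance of size $f(H)2^{O(m\log(2w)/w)}$. The exponent in [2] is $O(m/w^{1/4})$.

Given free variables $F\subseteq V$, an *answer* is the restriction of a solution to $F$. The *star size* of $(H,F)$ [15] is the largest number of pairwise non-adjacent vertices of $F$ that all have a neighbour in one component of $H-F$.

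**Theorem 4 (projections).** Assume $\mathrm{FPT}\ne\mathrm{W}[1]$. For a recursively enumerable class of pairs $(H,F)$, counting answers is FPT if and only if submodular width and star size are both bounded.

**Theorem 5 (circuits).** For every $H$ and all large $n$, some instance with at most $n$ tuples per relation has a solution set requiring $\{\cup,\times\}$-circuits of size $n^{\Omega(w/\sqrt{\log 2w})}$.

The previous lower bound was $n^{\Omega(w^{1/4})}$, against an upper bound of $n^{O(w)}$ [9].

We do not settle whether counting is possible with exponent exactly $w$, a question discussed in [8].

### Method and credit

Curticapean, Döring, Neuen and Wang [1] measure a graph by how many prescribed pairs can be linked in its blowups, and turn large capacity into hardness. We use this idea in both directions: a hypergraph either links many pairs or admits fast counting.

The algorithm splits the input relations by degrees, as in [13, 14]. This partitions the solution set, so it is suitable for counting. Our contribution is the bound on its exponent, which rests on two points.

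1. Marx's rounding and decomposition argument [2, Section 5] needs only degree bounds inside individual relations. It does not need a global submodular function. Section 4 gives a short proof in this generality.
2. Any cheap system of vertex lengths on a highly connected hypergraph has few balls covering almost all of the relevant measure (Lemma 11). Region growing [17] and the theorem of Arora, Rao and Vazirani [11] then lose factors depending only on the width, rather than on the size of $H$.

Routing through a middle vertex follows [1, Section 6] and goes back to Valiant. Minimax was used to relate separators to adaptive width in [6].

## 2. Definitions

We assume that $V\neq\emptyset$, that edges are nonempty, and that they cover $V$. Adjacency, paths and components refer to the primal graph $G$, in which each edge of $H$ is a clique. The word "edge" always means an edge of $H$. We write $\partial C$ for the neighbours of $C$ outside $C$.

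A path has a first and a last end, and may consist of one vertex. **An induced path meets each edge in at most two vertices.**

For a set function $b$, the *$b$-width* is the minimum, over tree decompositions of $G$, of the largest value of $b$ on a bag. A *fractional independent set* (FIS) is a vector $\nu\ge0$ on $V$ with $\nu(e)=\sum_{v\in e}\nu(v)\le1$ for every edge.

- $\mathrm{adw}(H)$ is the supremum of the $\nu$-width over all FIS $\nu$.
- $\mathrm{subw}(H)$ is the supremum of the $b$-width over monotone submodular $b$ with $b(\emptyset)=0$ and $b(e)\le1$ for all edges.
- $\#\mathrm{subw}(H)$ is defined likewise, but $b(X)+b(Y)\ge b(X\cup Y)+b(X\cap Y)$ is required only when $X\cap Y$ lies in an edge [5].

For vertex lengths $x\in\mathbb R_{\ge0}^V$, a path $P$ has length $x(P)=\sum_{v\in P}x_v$, including both ends. Let $d_x(A,B)\in[0,\infty]$ be the least length of an $A$–$B$ path. On vertices, $d_x$ satisfies the triangle inequality, although $d_x(v,v)=x_v$. Put
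$$\|x\|=\max_{\nu\text{ an FIS}}\sum_v x_v\nu(v).$$
For a probability distribution $y$ on $E$, put $x^y_v=\sum_{e\ni v}y_e$. Then
$$\|x^y\|\le1,\qquad x^y(P)=\sum_e y_e|P\cap e|.\tag{1}$$

The *congestion* of a random path $P$ is $\mathrm{cong}(P)=\max_e\mathbb E|P\cap e|$. The **linkage capacity** is
$$\gamma(H)=\max\{1/\mathrm{cong}(P):\text{the ends of }P\text{ are independent and identically distributed}\}.$$
The maximum exists by compactness. This is a flow version of the parameter in [1], for blowups that limit the total number of clones in each edge.

Given a probability measure $p$ on $V$, call $S$ *$p$-balanced* if every component of $G-S$ has measure at most $2/3$. Define
$$\sigma=\sigma(H)=\max_p\ \max_{\nu\text{ an FIS}}\ \min_{S\ p\text{-balanced}}\nu(S).$$
Point masses show that $\gamma,\sigma\ge1$.

**Lemma 6.** $\gamma/3\le\sigma\le a$.

*Proof.* Every tree decomposition has a $p$-balanced bag, so $\sigma\le a$.

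Let $P$ attain $\gamma$, with ends of law $p$. Then $\nu(v)=\gamma\Pr[v\in P]$ is an FIS. If $S$ is $p$-balanced, the ends lie in a common component of $G-S$ with probability at most $2/3$. Otherwise $P$ meets $S$. Hence $\nu(S)\ge\gamma/3$. ∎

## 3. The counting algorithm

A *degree system* consists of numbers $\delta(v\mid X)\ge0$, for $X\subseteq V$ and $v\notin X$, such that:

- **(D1)** $\delta(v\mid X')\le\delta(v\mid X)$ whenever $X'$ contains all neighbours of $v$ in $X$.
- **(D2)** For every ordering $v_1,\dots,v_r$ of an edge, $\sum_j\delta(v_j\mid v_1,\dots,v_{j-1})\le1$.

An ordered set $Z$ has a *marginal vector* $\mu$, given by $\mu(v)=\delta(v\mid Z_{<v})$ on $Z$ and zero elsewhere. **Every marginal vector is an FIS.** Indeed, for $v\in Z\cap e$, (D1) gives $\mu(v)\le\delta(v\mid Z_{<v}\cap e)$, and these bounds sum to at most 1 by (D2).

Let $c(Z)$ be the minimum of $\mu(Z)$ over the orderings of $Z$. Then
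$$c(\{v\})\le1,\qquad c(Z\cup Z')\le c(Z)+c(Z').$$
For the second inequality, list $Z$ and then $Z'\setminus Z$, following optimal orderings, and apply (D1).

Put $\bar c(X)=\min_{Z\supseteq X}c(Z)$. The **chain width** $\mathrm{chw}(H)$ is the supremum of the $\bar c$-width over all degree systems. It is a relative of the m-width of [14].

**Lemma 7.** $\#\mathrm{subw}(H)\le\mathrm{chw}(H)$.

*Proof.* Let $b$ be admissible for #subw, and write $b(v\mid X)=b(X\cup\{v\})-b(X)$. If $Y\subseteq X$ lies in an edge, the inequality for $X$ and $Y\cup\{v\}$ gives $b(v\mid X)\le b(v\mid Y)$. Therefore
$$\delta(v\mid X)=\min_{e\ni v}b(v\mid X\cap e)$$
satisfies (D1) and is at least $b(v\mid X)$. Telescoping gives (D2) and $b(Z)\le c(Z)$. By monotonicity, $b\le\bar c$. ∎

**Proposition 8.** Solutions can be counted in time $f(H)N^{\mathrm{chw}(H)+O(1)}$.

*Proof.* Assume all relations are nonempty. Fix an edge $e$ and an ordering $v_1,\dots,v_r$ of it. For $t\in R_e$ and $0\le j\le r$, let $n_j(t)$ count the tuples of $R_e$ that agree with $t$ on $v_1,\dots,v_j$. Put $\ell_j(t)=\lfloor\log n_j(t)\rfloor$. Partition $R_e$ according to the values $\ell_j(t)$, for all $j$ and all orderings simultaneously.

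For a part $R$, let $\deg_R(v\mid X)\ge1$ be the largest number of values of $v$ among tuples of $R$ with a common restriction to $X$. This is nonincreasing in $X$.

In $R_e$, a prefix of length $j-1$ occurring in $R$ has fewer than $2^{\ell_{j-1}+1}$ completions. Each of its extensions to $v_j$ occurring in $R$ has at least $2^{\ell_j}$. Hence, for every ordering,
$$\prod_j\deg_R(v_j\mid v_1,\dots,v_{j-1})\le\prod_j2^{\ell_{j-1}+1-\ell_j}\le M:=2^{|V|}N.$$

Choosing one part $R'_e$ for each edge gives a *subinstance*. There are at most $(1+\log N)^{f(H)}\le f'(H)N$ subinstances, and their solution sets partition the original solution set. In each subinstance,
$$\delta(v\mid X)=\min_{e\ni v}\log_M\deg_{R'_e}(v\mid X\cap e)$$
is a degree system.

By exhaustive search, find a tree decomposition of minimum $\bar c$-width, with an optimal ordered superset $Z$ of each bag. This takes $f(H)$ comparisons of products of integers.

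List assignments to $Z$ one variable at a time. At $v$, take an edge $e$ attaining $\delta(v\mid Z_{<v})$, and extend each listed assignment by the values that $R'_e$ permits given its restriction to $Z_{<v}\cap e$. The list never exceeds $M^{c(Z)}\le M^{\mathrm{chw}(H)}$ entries, and it contains the restriction of every solution. Project it to the bag.

Assign each edge to one bag containing it, and enforce its relation there. Solutions now correspond bijectively to consistent choices of one row per bag. The usual dynamic program on the tree counts these, using sorting to match rows. Finally, add the counts of the subinstances. ∎

For a semiring sum, multiply in the weight of each tuple at the bag responsible for its edge. Each solution contributes exactly once.

## 4. Large chain width forces high connectivity

**Lemma 9 (rounding).** Fix a degree system. If $d_x(A,B)\ge1$, then some set $S$ meets every $A$–$B$ path and has $c(S)\le24\|x\|$.

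*Proof.* Put $h(v)=d_x(A,v)$ and $U=\{v:x_v>0,\ h(v)<\infty\}$. For adjacent $u,v$ we have $h(v)\le h(u)+x_v$. Thus adjacent vertices of $U$ satisfy
$$|h(u)-h(v)|\le\max(x_u,x_v).\tag{2}$$
For $t\in(0,1]$, the set
$$S_t=\{v\in U:h(v)-x_v<t\le h(v)\}$$
meets every $A$–$B$ path, since it contains the first vertex of the path with $h\ge t$.

For $v\in U$, its *scale* $s(v)$ is the integer power of two with $x_v\le s(v)<2x_v$. Its *cell* is $\lfloor h(v)/s(v)\rfloor$. Order $U$ by decreasing scale. Within a scale, put even cells before odd cells, and break ties arbitrarily. Let $\mu$ be the marginal vector of this ordering.

Obtain $\bar S_t$ from $S_t$ by repeatedly adding all earlier neighbours in $U$ of its members. Using the inherited ordering, (D1) gives $c(\bar S_t)\le\mu(\bar S_t)$.

Let $u\in\bar S_t$. There is a path from $S_t$ to $u$ that moves earlier in the ordering at every step, so its scales are nondecreasing. Consider its segment at scale $s$. By (2), consecutive cells differ by at most one. A move from an even cell to an odd cell is impossible, so the cell changes at most once. Hence $h$ differs by less than $2s$ between the ends of the segment.

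The step entering the segment changes $h$ by at most $s$. For the first segment, the initial value of $h$ is within $s$ of $t$. Summing over scales gives
$$|h(u)-t|\le3\bigl(s(u)+s(u)/2+\cdots\bigr)\le12x_u.$$
For uniform $t$, it follows that $\Pr[u\in\bar S_t]\le24x_u$. Since $\mu$ is an FIS, $\mathbb E\,\mu(\bar S_t)\le24\|x\|$. ∎

Call a probability measure $p$ on $V$ **$(\alpha,k)$-robust** if
$$d_x(A,B)\le\|x\|/k\quad\text{for all }x\ge0\text{ and all }A,B\text{ with }p(A),p(B)\ge\alpha.$$
The sets $A$ and $B$ may overlap.

**Proposition 10.** Let $0<\alpha\le1\le k$. If no $(\alpha,k)$-robust measure exists, then $\mathrm{chw}(H)\le50k/\alpha$.

*Proof.* Fix a degree system. For every $p$, rescaling a violation of robustness gives $A,B,x$ with $p(A),p(B)\ge\alpha$, $d_x(A,B)\ge1$ and $\|x\|\le k$. (If the distance is infinite, take $x=0$.) Lemma 9 gives a set of cost at most $24k$ whose removal leaves only components of measure at most $1-\alpha$, because each component misses $A$ or $B$.

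Put $K=25k/\alpha$. We prove the following by induction on $|C|$:

> If $c(W)\le K$ and $C$ is a component of $G-W$, then $G[C\cup\partial C]$ has a tree decomposition with $\partial C$ inside one bag and $\bar c\le K+25k$ on every bag.

Let $\mu$ be the marginal vector of an optimal ordering of $W$. Apply the first paragraph to $\mu$ normalized, or to any measure if $\mu=0$. Add one vertex of $C$ to the resulting set. We obtain $S$ with $c(S)\le25k$ and $S\cap C\ne\emptyset$, such that $\mu(D)\le(1-\alpha)K$ for every component $D$ of $G-S$.

Take $\partial C\cup(S\cap C)$ as the root bag. It lies in $W\cup S$, which has cost at most $K+25k$.

Let $C'$ be a component of $G[C]-S$, and let $D$ be the component of $G-S$ containing it. Then $C'$ is a component of $G-W'$, where $W'=S\cup(W\cap D)$. Order $W'$ by listing $S$ optimally, followed by $W\cap D$ in its old order. All neighbours of a vertex of $D$ lie in $D\cup S$, so (D1) gives
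$$c(W')\le c(S)+\mu(D)\le25k+(1-\alpha)K=K.$$
Induction applies to $C'$. The root bag contains $\partial C'$, so we can attach the resulting decomposition to it. This proves the claim.

Apply the claim with $W=\emptyset$ to each component of $G$. ∎

## 5. Few balls suffice

Suppose $p$ is $(\alpha,k)$-robust and $\|x\|<k$. Then
$$\text{any two sets of measure at least }\alpha\text{ are at distance less than }1.\tag{3}$$
We also use a simple grouping fact. If disjoint sets each have measure below $\alpha$, and their total measure is at least $\alpha$, then some union of them has measure in $[\alpha,2\alpha)$.

**Lemma 11.** Let $p$ be $(\alpha,k)$-robust, with $\alpha\le1/3$ and $k\ge1$, and let $\|x\|<k$. There are at most $2k$ disjoint *clusters* $U_j$, of total measure greater than $1-\alpha$, and vertices $t_j$ such that $d_x(v,t_j)\le4$ for all $v\in U_j$.

*Proof.* Let $Z=\{v:x_v\ge1\}$. Since $d_x(Z,Z)\ge1$, (3) gives $p(Z)<\alpha$.

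Any union of components of $G-Z$ is at distance at least 1 from its complement in $V$. By (3) and the grouping fact, some component $U$ has measure at least $\alpha$. By (3) again, $p(U)>1-\alpha$.

Choose a maximal set $T\subseteq U$ whose distinct members are at distance greater than 4. Every vertex of $U$ is within distance 4 of $T$. It remains to show that $|T|\le2k$, and we may assume $|T|\ge2$.

For each $t\in T$, take an induced path in $G[U]$ from $t$ to another member of $T$. Let $P_t$ be its shortest prefix of length at least 1. All vertex lengths in $U$ are below 1, so $x(P_t)<2$.

No edge meets two of these prefixes, since their starting points would then be at distance less than 4. An edge meets any one prefix in at most two vertices. Hence weight $1/2$ on the union of the prefixes is an FIS. Therefore $|T|/2\le\|x\|<k$. ∎

## 6. From robustness to linkages

**Lemma 12.** Let $p$ be $(\alpha,k)$-robust with $\alpha=1/20$ and $k\ge1$, and let $\|x\|<k$. Some set of measure greater than $19/20$ has all pairwise distances at most $\Lambda=18\log(40k)+10$.

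*Proof.* Take the clusters of Lemma 11. Join two clusters in an auxiliary graph if their distance is less than 1.

Repeat the following while the remaining clusters have total measure at least $\alpha$. Choose a remaining cluster of measure at least $\alpha/(2k)=1/(40k)$. Let $B_i$ be the union of the clusters within $i$ steps of it in the remaining auxiliary graph. Take the least $i$ with $p(B_{i+1})<2p(B_i)$. Then $i\le\log(40k)$. Call $B_i$ a *core*, and delete the clusters of $B_{i+1}$.

Distinct cores are at distance at least 1, and their total measure is at least $(1-2\alpha)/2\ge3\alpha$. By (3) and the grouping fact, some core $A$ has measure at least $\alpha$. Its diameter is at most $8(2i+1)+2i\le\Lambda-2$.

By (3), the vertices at distance at least 1 from $A$ have measure below $\alpha$. The other vertices form the required set. ∎

**Lemma 13 (two-step routing).** Suppose the pair of ends of a random path $P$ has law $q\le\frac{10}{9}\,p\otimes p$, for some probability measure $p$. Then $\mathrm{cong}(P)\ge1/(6\gamma)$.

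*Proof.* Write $q(u,v)=\frac{10}{9}g(u,v)p(u)p(v)$ with $0\le g\le1$. The mean of $g$ under $p\otimes p$ is $9/10$. Call $u$ *good* if $\sum_vp(v)g(u,v)\ge3/4$. By Markov's inequality, the good vertices have measure at least $3/5$. For good $u,u'$,
$$\sum_vp(v)\min\{g(u,v),g(u',v)\}\ge1/2.$$

Choose $u,u'$ independently from $p$ conditioned on being good. Choose $v$ with probability proportional to the summand above. The law of $(u,v)$ is at most $\frac53\cdot2\cdot\frac9{10}q=3q$, and so is the law of $(u',v)$.

Sample $P$ conditioned on having ends $(u,v)$, and again conditioned on having ends $(u',v)$. The union contains a $u$–$u'$ path. This random path has independent, identically distributed ends, and congestion at most $6\,\mathrm{cong}(P)$. ∎

**Proposition 14.** $\mathrm{chw}(H)=O(\gamma\log2\gamma)$.

*Proof.* We may assume $k=\mathrm{chw}(H)/2000>1$. Proposition 10 gives a $(1/20,k)$-robust measure $p$. Let $\mathcal Q$ be the polytope of path distributions whose end law is at most $\frac{10}{9}p\otimes p$.

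Given a distribution $y$ on $E$, apply Lemma 12 to $(k/2)x^y$. Choose two ends independently from $p$ conditioned on the resulting set, and join them by a shortest path. Since $(20/19)^2<10/9$, this distribution belongs to $\mathcal Q$. By (1), it satisfies
$$\sum_ey_e\,\mathbb E|P\cap e|\le2\Lambda/k.$$
By the minimax theorem, a single member of $\mathcal Q$ has congestion at most $2\Lambda/k$. Lemma 13 gives $k\le12\gamma\Lambda$, and hence $k=O(\gamma\log2\gamma)$. ∎

Propositions 8 and 14, together with $\gamma\le3w$, already prove that counting is FPT for bounded submodular width.

## 7. The sharp bound in terms of adaptive width

We use the following structure theorem.

**Theorem (Arora, Rao and Vazirani [11, Theorem 1]).** For every $\eta>0$ there is $\beta>0$ with the following property. Let $z_1,\dots,z_n$, with $n\ge2$, be unit vectors, not necessarily distinct. Suppose the numbers $\rho_{ij}=|z_i-z_j|^2/4$ satisfy the triangle inequality and have average at least $\eta$. Then there are $I,J\subseteq[n]$, each of size at least $\beta n$, with $\rho_{ij}\ge\beta/\sqrt{\log n}$ for all $i\in I$ and $j\in J$.

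**Proposition 15.** $\mathrm{chw}(H)=O(\sigma\sqrt{\log2\sigma})$.

*Proof.* Take $\beta$ for $\eta=1/25$. Put $\alpha=\min\{1/100,\beta/2\}$ and $k=\alpha\,\mathrm{chw}(H)/100$. We may assume $k>1$. Proposition 10 gives an $(\alpha,k)$-robust measure $p$. Taking $x$ to be the indicator of $v$ shows that $p(v)<\alpha$ for every vertex $v$.

By minimax, there is a random $p$-balanced set $S$ whose marginals $x_v=\Pr[v\in S]$ satisfy $\|x\|\le\sigma$. Put $\tau=2\sigma/k$. If $\tau>1/100$ we are done, so assume $\tau\le1/100$.

Give an independent uniform sign to each component of $G-S$ and to each vertex of $S$. Let $\xi_v$ be the sign received by $v$. These random variables are unit vectors in a finite-dimensional $L^2$ space, and
$$\rho(u,v)=\Pr[\xi_u\ne\xi_v]=|\xi_u-\xi_v|^2/4$$
satisfies the triangle inequality. The ends of a path avoiding $S$ have equal signs, so $\rho\le d_x$. Each signed part has measure at most $2/3$, so the mean of $\rho$ under $p\otimes p$ is at least $1/6$.

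Apply Lemma 11 to $x/\tau$. It gives clusters with $\rho(v,t_j)\le4\tau$ for $v\in U_j$. Put $m=2k/\alpha$, and take $n_j=\lfloor m\,p(U_j)\rfloor$ copies of $\xi_{t_j}$. Their total number $n$ satisfies $(1-2\alpha)m\le n\le m$.

There is a measure $p'\le p$, supported on the clusters, with $p'(U_j)=n_j/m$. Replacing $p$ by $p'$ lowers the integral of $\rho$ by at most $4\alpha$. Moving vertices to their centres lowers it by at most another $8\tau$. So the average of $\rho$ over the $n$ copies is at least
$$1/6-4\alpha-8\tau>1/25.$$

Take $I,J$ from the structure theorem. Let $A$ and $B$ be the unions of the clusters having a copy in $I$ and in $J$, respectively. Both have measure at least $\beta n/m\ge\alpha$. Robustness gives $d_x(A,B)\le\sigma/k<\tau$. Consequently
$$\frac{\beta}{\sqrt{\log(2k/\alpha)}}\le9\tau=\frac{18\sigma}{k}.$$
Hence $k=O(\sigma\sqrt{\log2\sigma})$. ∎

Proposition 8, Proposition 15 and Lemma 6 prove Theorem 1(1).

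### Proof of Theorem 2

The inequalities follow from Lemmas 6 and 7 and Propositions 14 and 15. It remains to give the two families.

**Adaptive width.** Let $H_d$ have vertex set $\{0,1\}^d\times[d]$. Its edges are the sets $K_z=\{z\}\times[d]$, and the pairs $\{(z,i),(z',i)\}$ where $z,z'$ differ exactly in coordinate $i$.

The function $b(X)=\frac12|\{z:X\cap K_z\ne\emptyset\}|$ is admissible for subw. Contracting every $K_z$ turns a tree decomposition of $H_d$ into one of the $d$-cube. The cube has treewidth $\Omega(2^d/\sqrt d)$ [12], so $w=\Omega(2^d/\sqrt d)$.

Now fix an FIS $\nu$. For a subcube $Q$ with a set $I$ of $j\ge1$ free coordinates, $\nu(Q\times I)\le2^j$. So some $i\in I$ has $\nu(Q\times\{i\})\le2^j/j$. Deleting $Q\times\{i\}$ from $Q\times I$ leaves two mutually non-adjacent sets of the same form, of dimension $j-1$.

Recurse from the whole cube. At each node, take as the bag all vertices deleted there or at an ancestor. This is a tree decomposition, so
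$$a\le\sum_{j=1}^d2^j/j=O(2^d/d).$$
Thus $a\sqrt{\log2a}=O(2^d/\sqrt d)=O(w)$.

**Linkage capacity.** As in [1], take cubic expanders on $n$ vertices. They have treewidth $\Omega(n)$, so $\nu\equiv1/2$ gives $a=\Omega(n)$.

If $P$ attains $\gamma$, each vertex lies on $P$ with probability at most $1/\gamma$. Hence $\mathbb E|P|\le n/\gamma$, and the law of each end has atoms at most $1/\gamma$. A ball of radius $r$ has at most $3\cdot2^r$ vertices. So with probability at least $1/2$, the ends are more than $\log(\gamma/6)$ steps apart. Therefore $\gamma\log2\gamma=O(n)=O(a)$. ∎

## 8. From linkages to hardness

A constraint must be checked inside one edge. We therefore gather the linkage at $\Omega(\gamma)$ edges.

**Lemma 16.** For $r=\lceil\gamma/40\rceil$, there are edges $e_1,\dots,e_r$ and jointly distributed connected sets $T_1,\dots,T_r$ such that the sets always have a common vertex, $T_i$ always meets $e_i$, and
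$$\sum_i\Pr[T_i\cap e\ne\emptyset]\le1040\quad\text{for every edge }e.$$

*Proof.* Let $P$ attain $\gamma$, with law $\pi$ and ends of law $p$. By shortcutting, assume that $P$ is induced.

By Lemma 13, every path distribution $\pi'\le\frac{10}{9}\pi$ has congestion at least $1/(6\gamma)$. By minimax, some distribution $y$ on $E$ satisfies $\mathbb E_{\pi'}x^y(P)\ge1/(6\gamma)$ for all such $\pi'$. Hence
$$\Pr_\pi[x^y(P)\ge1/(6\gamma)]>1/10,$$
since otherwise conditioning on the complementary event would give a contradiction.

An edge drawn from $y$ meets any fixed path in this event with probability at least $1/(12\gamma)$, because the path is induced. Draw $\lceil12\gamma\rceil\le13\gamma$ edges independently. They meet such a path with probability greater than $1/2$. We can therefore fix a list of at most $13\gamma$ edges that meets $P$ with probability at least $1/20$.

Let $\mathcal E_i$ be the event that the $i$th edge is the first on the list to meet $P$. These events are disjoint, and each has probability at most $1/\gamma$. Those of probability below $1/(520\gamma)$ contribute at most $1/40$ in total. So at least $r$ events have probability at least $1/(520\gamma)$. Keep $r$ of them, with their edges.

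Draw a hub $h$ from $p$. Independently of $h$, draw $P_i$ from $\pi$ conditioned on $\mathcal E_i$, and let $u_i$ be its first end. Draw $P'_i$ from $\pi$ conditioned on having ends $(u_i,h)$. Put $T_i=P_i\cup P'_i$.

The laws of the $P_i$ sum to at most $520\gamma\pi$. The laws of the pairs $(u_i,h)$ thus sum to at most $520\gamma\,p\otimes p$, so the laws of the $P'_i$ also sum to at most $520\gamma\pi$. Since $\pi$ has congestion $1/\gamma$, the bound follows. ∎

### Proof of Theorem 3

For given edges, the existence of a joint law as in Lemma 16 is a rational linear program. Feasibility forces $r\le1040|E|$. So in time $f(H)$ we can find edges and a law for the largest feasible $r$.

The *type* of a Boolean variable is the set $J\subseteq[r]$ of constraints containing it. Suppose $n_J$ variables have type $J$. Assign to each such variable $z$ a set $T_z\subseteq V$, using each set $T$ at most
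$$\Bigl\lceil n_J\Pr\Bigl[\bigcup_{i\in J}T_i=T\Bigr]\Bigr\rceil$$
times. Each $T_z$ is connected and meets $e_i$ for all $i\in J$. The set $X_e=\{z:T_z\cap e\ne\emptyset\}$ satisfies
$$|X_e|\le\sum_Jn_J\sum_{i\in J}\Pr[T_i\cap e\ne\emptyset]+2^{r+|V|}\le1040L+f(H).$$

Now list local assignments, as in [1, 2]. A value of $v$ is an assignment to $\{z:v\in T_z\}$. The relation $R_e$ lists the tuples induced by those assignments to $X_e$ that satisfy every constraint $i$ with $e_i=e$.

Since $T_z$ is connected, all copies of $z$ agree in any solution. So the solutions of the two systems correspond bijectively. The construction takes time $f(H)2^{O(L)}$. ∎

### Proof of Theorem 1(2)

The edges of the hypergraph of $A$ are the entry sets of its tuples. Elements occurring in no tuple only multiply the count by a known factor, so we ignore them.

Given a target structure, intersect the constraints imposed by tuples of $A$ with the same entry set. This gives an instance whose solutions are the homomorphisms. Tractability follows from part (1).

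For hardness, we reduce from counting $k$-cliques, which is #W[1]-hard [18]. For an $n$-vertex graph, take $k\ge2$ blocks of $\lceil\log n\rceil$ bits. For each $i<j$, require blocks $i$ and $j$ to encode adjacent vertices in increasing order. Enumerate $\mathcal A$ until the hypergraph of some $A$ admits a law as in Lemma 16 with $r\ge\binom k2$. By Theorem 2, this terminates. The construction of Theorem 3 gives an instance of size $f(k)n^{O(1)}$ whose solutions are the $k$-cliques.

The last step is the standard argument of [3]. Form a structure $B$ whose elements are pairs of a variable and a value. For each tuple $(v_1,\dots,v_s)$ in a relation of $A$, with entry set $e$, and each $t\in R_e$, put $((v_1,t(v_1)),\dots,(v_s,t(v_s)))$ in the corresponding relation of $B$. The first projection $\mathrm{pr}:B\to A$ is a homomorphism.

Inclusion–exclusion over the substructures induced by $\mathrm{pr}^{-1}(X)$, for $X\subseteq V$, counts the homomorphisms $g:A\to B$ for which $\mathrm{pr}\circ g$ is surjective, and hence an automorphism. Their number is $|\mathrm{Aut}(A)|$ times the number of solutions. ∎

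## 9. Projections: proof of Theorem 4

**Tractability.** Let $s$ be the star size, let $C$ be a component of $G-F$, and let $\nu$ be an FIS. Take a tree decomposition of $\nu$-width at most $a$, and turn its bags into cliques. The resulting graph is chordal, hence perfect, and $\partial C$ has independence number at most $s$ in it. So $s$ cliques, and therefore $s$ bags, cover $\partial C$. Thus $\nu(\partial C)\le sa$.

Marginal vectors are FIS, so $c(\partial C)\le sa$ in every degree system. The listing procedure of Proposition 8 therefore produces $f(H)N^{sa+O(1)}$ candidates for the projection of the solution set to $\partial C$. Test each candidate using Theorem 1(1). This computes the projection exactly.

We may assume that the instance is satisfiable and that $F\ne\emptyset$. Let $H'$ be the hypergraph on $F$ whose edges are the edges of $H$ inside $F$ and the nonempty sets $\partial C$. Equip it with the original relations and the computed projections, intersecting relations on equal sets. Its solutions are exactly the answers, because different components can be completed independently.

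We claim that $\gamma(H')\le2\gamma(H)$. Take an optimal random path $P'$ in $H'$, which we may assume is induced. Each step of $P'$ between vertices non-adjacent in $G$ lies in some $\partial C$. Each $C$ is needed at most once, since $|P'\cap\partial C|\le2$. Realize each such step through an induced path of $G[C]$, obtaining a path $P$ of $G$ with the same ends.

An edge $e\subseteq F$ has $|P\cap e|=|P'\cap e|$. An edge meeting $C$ has $|P\cap e|\le2|P'\cap\partial C|$. This proves the claim. Propositions 8 and 14 now count the answers in FPT time.

**Hardness.** If submodular width is unbounded, deciding whether an answer exists is W[1]-hard, by [6] or by the clique reduction in Section 8.

If star size is unbounded, we use the idea of [15]. Find $(H,F)$ with pairwise non-adjacent $y_1,\dots,y_k\in\partial C$. Let each $y_l$ range over the vertices of an input graph on $n$ vertices. Let each vertex of $C$ range over witnesses $(i,j,u,u')$, where $i<j$ and $u,u'$ are equal or non-adjacent. All other variables have one value.

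An edge meeting $C$ requires its vertices in $C$ to carry the same witness $(i,j,u,u')$. If it contains $y_i$, it also requires $y_i=u$. If it contains $y_j$, it requires $y_j=u'$. Other edges impose no restriction. Each edge contains at most one $y_l$, so each relation has at most $k^2n^3$ tuples.

The answers are exactly the $k$-tuples that are not cliques. Their number determines the number of $k$-cliques. ∎

## 10. Circuits: proof of Theorem 5

A $\{\cup,\times\}$-circuit has inputs that assign one value to one variable. Its binary gates take unions of relations on the same variables, or products of relations on disjoint variables. We use random relations and rectangles, following [9].

By Proposition 15, it suffices to prove a lower bound of $n^{\sigma-o(1)}$. If $\sigma=1$, let one variable take $n$ values and every other variable one value. This requires $n$ inputs. Otherwise, let $p,\nu$ attain $\sigma>1$. Every atom of $p$ is below $1/3$, since no singleton can be $p$-balanced.

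Give $v$ a domain of size $\lfloor n^{\nu(v)}\rfloor$, and let $\Pi$ be the product of the domain sizes. Each edge has at most $n$ possible tuples. Keep each tuple independently with probability $1/2$.

The number of solutions has mean $2^{-|E|}\Pi$ and is at most $\Pi$. So it is at least $2^{-|E|-1}\Pi$ with probability at least $2^{-|E|-1}$.

Put $t=\lceil3\log n\rceil$. For a split of an edge into two nonempty parts, the probability that its relation contains a $t\times t$ product is at most $n^{2t}2^{-t^2}=o(1)$. For large $n$, we can therefore fix an instance with at least $2^{-|E|-1}\Pi$ solutions and no such product.

Consider a circuit for its solution set. Each solution has a derivation tree, which uses one child at a union and both children at a product. Descend this tree, always choosing a child whose variable set has the larger measure. We reach a gate $g$ whose variable set $A$ satisfies $1/3<p(A)\le2/3$.

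The solutions having a derivation through $g$ form a product across $(A,V\setminus A)$, because their subtrees at $g$ can be exchanged. For each edge meeting both sides, this product has fewer than $t$ projections to one of the two parts of the edge. Let $S$ be the union of these parts.

Every component of $G-S$ lies within one side. So $S$ is $p$-balanced, and $\nu(S)\ge\sigma$. The product therefore contains at most
$$t^{|E|}\prod_{v\notin S}\lfloor n^{\nu(v)}\rfloor\le t^{|E|}2^{|V|}n^{-\sigma}\Pi$$
solutions. Covering all solutions requires $n^{\sigma-o(1)}$ gates. ∎
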